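\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\baselineskip=15pt

\title[Faces of the nef cone]{On the faces of the nef cone\\[5pt]
of a projective variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C20, 14C17, 14J60}

\keywords{Nef cone, Nakai--Moishezon criterion, nef threshold, principal bundle}


\begin{abstract}
Let $X$ be a projective variety over an algebraically closed field, and let
$\alpha$ and $\beta$ be nef real classes on $X$. We prove that
$\alpha-\epsilon\beta$ is nef for some $\epsilon>0$ if and only if
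$\alpha^{d-1}\cdot\beta\cdot V=0$ for every subvariety $V$, of any dimension
$d\geq 1$, with $\alpha^d\cdot V=0$. This extends the Nakai--Moishezon
criterion from the interior of the nef cone to all of its faces. It follows
that every face of the nef cone is exposed, that every nef threshold of one
divisor with respect to another is algebraic, and that the minimal slope of a
relatively nef divisor over a curve is rational whenever it is finite.

These results come from a finiteness theorem: an increasing sequence of
classes is eventually nef provided that, on each subvariety separately, its
top self--intersection is eventually nonnegative. The same method
characterizes the principal bundles whose instability on curves is bounded by
a multiple of a given nef divisor.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective variety over an algebraically closed field of any
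characteristic. Let $N^1(X)$ be the real vector space of numerical classes of
$\mathbb R$--Cartier divisors on $X$, and let $\Nef(X)\subset N^1(X)$ be the
cone of numerically effective, or nef, classes. We write $\beta\leq\alpha$ if
$\alpha-\beta$ is nef. A subvariety $V\subset X$ of dimension $d\geq 1$ is
called \textit{null} for a nef class $\alpha$ if $\alpha^d\cdot V=0$.

The Nakai--Moishezon criterion, proved for real classes by Campana and
Peternell \cite{CP}, says that a nef class is in the interior of $\Nef(X)$
exactly when it has no null subvarieties. Any nef class $\alpha$ lies in the
relative interior of a unique face of $\Nef(X)$, namely
$$
F(\alpha)\,=\,\{\beta\in\Nef(X)\,\mid\,\beta\leq c\alpha\ \text{ for some }\ c>0\}\, .
$$
Our main result determines this face from the null subvarieties of $\alpha$
(see Theorem \ref{thm.face}):

\begin{theorem}\label{thm.A}
For nef classes $\alpha$ and $\beta$ on $X$, the conditions below are
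equivalent.
\begin{enumerate}
\item The class $\alpha-\epsilon\beta$ is nef for some $\epsilon>0$.
\item For every subvariety $V$ there is $\epsilon_V>0$ such that
$(\alpha-\epsilon_V\beta)\vert_V$ is pseudoeffective.
\item Every null subvariety $V$ of $\alpha$ satisfies
$\alpha^{\dim V-1}\cdot\beta\cdot V=0$.
\item The classes $\alpha$ and $\alpha+\beta$ have the same null subvarieties.
\end{enumerate}
\end{theorem}

The class $\alpha$ need not be rational, big or effective, and it may have
infinitely many maximal proper null subvarieties. The content of the theorem
is that a single $\epsilon$ serves for all subvarieties.

When $\beta$ is ample, the equivalence of (1) and (4) is the theorem of
\cite{CP}. When $\alpha$ is semiample, the problem is one of comparing a class
with pullbacks under a morphism; see \cite{Leh} for results of that kind. In
general no such morphism exists. For instance, Mumford's example is a nef
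divisor of square zero on a ruled surface which has positive degree on every
curve \cite[Chapter I, Example 10.6]{Ha}.

A face of a convex cone need not be cut out by a supporting hyperplane; the
faces that are cut out in this way are called \textit{exposed}. Can a nef cone
have a face which is not exposed? Theorem \ref{thm.A} shows that it cannot
(Corollary \ref{cor.exp}):

\textit{Every face of $\Nef(X)$ has the form $\Nef(X)\cap z^\perp$, where $z$
belongs to the closed cone of curves of $X$.}

The closed cone of curves also maps onto the dual cone of every face
(Proposition \ref{pr.lift}). For these two properties of general convex cones
see \cite{Pa}; the first one was proved for hyperbolicity cones by Renegar
\cite{Re}.

We deduce Theorem \ref{thm.A} from the following finiteness theorem (see
Theorem \ref{thm.seq}):

\begin{theorem}\label{thm.B}
Let $\gamma_1\leq\gamma_2\leq\cdots$ be classes in $N^1(X)$. Assume that for
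each subvariety $V\subset X$ we have $\gamma_i^{\dim V}\cdot V\geq 0$ for
infinitely many $i$. Then $\gamma_i$ is nef for all large $i$.
\end{theorem}

The starting point of the proof is the criterion of Miyaoka
\cite[Theorem 3.1]{Mi} for semistability of a vector bundle over a curve,
together with its extension to principal bundles by Biswas and Bruzzo
\cite{BB}. There semistability prevents a certain divisor from being big, the
top self--intersection of this divisor is zero, and the divisor turns out to
be nef. In Section \ref{s.2} we show that the same conclusion holds for any
class which is nef on one hyperplane section. This step rests on the
cohomological ampleness criterion of de Fernex, K\"uronya and Lazarsfeld
\cite{dFKL}, extended to all fields by Murayama \cite{Mu}. Theorem \ref{thm.B}
is proved in Section \ref{s.3}, and Theorem \ref{thm.A} in Section \ref{s.4}.

Section \ref{s.5} contains applications. By \cite{CP}, a rational line in
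$N^1(X)$ that meets the ample cone can leave $\Nef(X)$ only at algebraic
points. We prove this for every rational line (Corollary \ref{cor.alg}). We
then extend Miyaoka's description of the nef cone of a projective bundle over
a curve to arbitrary relatively nef divisors (see Theorem \ref{thm.fib}):

\begin{theorem}
Let $X\longrightarrow B$ be a surjective morphism to a smooth projective
curve, with fiber class $F$. Let $L$ be a Cartier divisor such that $L-tF$ is
nef for some $t\in\mathbb R$. Then the largest such $t$ is
$$
\min_V\ \frac{L^{\dim V}\cdot V}{(\dim V)\,(L^{\dim V-1}\cdot F\cdot V)}\, ,
$$
taken over the subvarieties for which the denominator is positive. The minimum
is attained, so it is a rational number.
\end{theorem}

This number is the absolute minimum of the height defined by $L$ over the
function field of $B$. For relatively ample $L$ the formula follows from
\cite{CP}; the arithmetic analogue of the Nakai--Moishezon criterion is due to
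Zhang \cite{Zh}. In the theorem above, $L$ need not even be big on the fibers.

Finally, let $E_G$ be a principal bundle with a simple structure group over a
complex projective variety, and let $D$ be a nef divisor on this variety. In
Section \ref{s.6} we determine when the instability of $E_G$ on curves is
bounded by a constant times the degree of $D$ (Theorem \ref{thm.G}). The
bundles with this property for $D=0$ are the ones studied in \cite{BB}.

\section{Criterion for nefness of a class that is nef on a divisor}\label{s.2}

Varieties are integral and projective, and subvarieties are closed. Let $X$ be
a variety of dimension $n\geq 1$. We will use the following standard facts;
see \cite[Sections 1.4, 1.6 and 2.2]{La}, and also \cite{Cu} for arbitrary
characteristic.

Intersection numbers of nef classes with a subvariety are nonnegative. The
volume is a continuous function on $N^1(X)$, and $\vol(\alpha)=\alpha^n$ when
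$\alpha$ is nef. A class is big, meaning that its volume is positive, if and
only if it is the sum of an ample class and the class of an effective
$\mathbb R$--Cartier divisor. Any two nef classes satisfy the
Khovanskii--Teissier inequality
\begin{equation}\label{KT}
(\alpha^{n-1}\cdot\beta)^n\,\geq\,(\alpha^n)^{n-1}(\beta^n)\, .
\end{equation}

For a Cartier divisor $L$ on $X$, set
$$
\widehat h^i(L)\,=\,\limsup_{m\to\infty}\,\frac{\dim H^i(X,\,mL)}{m^n/n!}\, .
$$
So $\widehat h^0=\vol$. Each $\widehat h^i$ extends to a function on
$\mathbb R$--Cartier divisors which is homogeneous of degree $n$ and
continuous on every finite dimensional subspace \cite{Ku1},
\cite[Section 3.4]{BGJKM}. We need the following result, which is
\cite[Theorem 4.1]{dFKL} in the generality of \cite[Theorem B]{Mu}.

\begin{theorem}\label{thm.dFKL}
Let $\Delta$ be an $\mathbb R$--Cartier divisor on $X$. Suppose there are a
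very ample Cartier divisor $A$ and a number $\epsilon>0$ such that
$\widehat h^i(\Delta-tA)=0$ for all $i>0$ and all $0\leq t<\epsilon$. Then
$\Delta$ is ample.
\end{theorem}

\begin{proposition}\label{pr.key}
Let $\Gamma$ be an $\mathbb R$--Cartier divisor on $X$, and let $Y$ be a
nonzero effective nef Cartier divisor such that $\Gamma\vert_Y$ is nef. Assume
that $A=a\Gamma+bY$ is a very ample Cartier divisor for some $a\geq 0$ and
$b>0$. Then
$$
\vol(\Gamma)\,\geq\,\Gamma^n\, ,
$$
with equality if and only if $\Gamma$ is nef. In particular, if $\Gamma$ is
not big and $\Gamma^n\geq 0$, then $\Gamma$ is nef.
\end{proposition}

The hypothesis on $A$ holds with $a=0$ if $Y$ is very ample. The case $a>0$
will be needed only in Section \ref{s.6}.

\begin{proof}
Fix a finite dimensional real vector space of divisors which is spanned by
Cartier divisors and contains $\Gamma$ and $Y$. Let $U$ be the set of all
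$\Delta$ in this space such that $\Delta\vert_Y$ is ample and $\Delta+uY$ is
ample on $X$ for some $u\geq 0$. This is an open cone. Since $Y$ is nef, $U$
is preserved by adding positive multiples of $Y$.

For $s>0$ and small $\epsilon>0$, all the coefficients in
$$
\Gamma+sY\,=\,\epsilon A+(1-\epsilon a)\Gamma+(s-\epsilon b)Y
$$
are positive, so this divisor is ample on $Y$. Moreover, $\Gamma+uY$ is ample
on $X$ for large $u$. Indeed, for $a>0$ it equals $A/a+(u-b/a)Y$, while for
$a=0$ the divisor $Y$ is itself ample. Hence $\Gamma+sY\in U$ for all $s>0$,
and $\Gamma$ lies in the closure $\overline U$.

Take a Cartier divisor $L\in U$. Since $L\vert_Y$ is ample and
${\mathcal O}_Y(Y)$ is nef, the vanishing theorem of Fujita \cite{Fu},
\cite[Theorem 1.4.35]{La} gives an integer $m_0$ such that
$$
H^i(Y,\,{\mathcal O}_Y(mL+jY))\,=\,0
$$
for all $i>0$, $m\geq m_0$ and $j\geq 0$. Consider the exact sequences
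$$
0\longrightarrow{\mathcal O}_X(mL+(j-1)Y)\longrightarrow{\mathcal O}_X(mL+jY)
\longrightarrow{\mathcal O}_Y(mL+jY)\longrightarrow 0\, .
$$
They show that for $m\geq m_0$ and $j\geq 0$ the map
$$
H^i(X,\,mL)\,\longrightarrow\,H^i(X,\,mL+jY)
$$
is surjective if $i=1$ and bijective if $i\geq 2$. Take $j=mu$, where $u$ is a
positive integer with $L+uY$ ample. Serre vanishing then gives
$H^i(X,\,mL)=0$ for $i\geq 2$ and large $m$ (more general vanishing theorems
of this type are proved in \cite{Ku2}). By the asymptotic Riemann--Roch
theorem we get $\widehat h^1(L)=\vol(L)-L^n$. The surjectivity for $i=1$ gives
$\widehat h^1(L+vY)\leq\widehat h^1(L)$ for every integer $v\geq 0$.

By homogeneity and continuity, for all $\Delta\in\overline U$, $s\geq 0$ and
$i\geq 2$ we have
\begin{equation}\label{eq.h1}
\widehat h^i(\Delta)\,=\,0\qquad\text{and}\qquad
0\,\leq\,\widehat h^1(\Delta+sY)\,\leq\,\widehat h^1(\Delta)\,=\,\vol(\Delta)-\Delta^n\, .
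\end{equation}
Setting $\Delta=\Gamma$ we obtain the inequality in the proposition. It is an
equality when $\Gamma$ is nef.

Conversely, assume that $\vol(\Gamma)=\Gamma^n$. By Eq. \eqref{eq.h1} we have
$\widehat h^i(\Gamma+sY)=0$ for all $i>0$ and $s\geq 0$. Fix $s>0$. For small
$t\geq 0$, the divisor
$$
\Gamma+sY-tA\,=\,(1-ta)\Gamma+(s-tb)Y
$$
is a positive multiple of $\Gamma+s'Y$ for some $s'>0$. Theorem
\ref{thm.dFKL} therefore shows that $\Gamma+sY$ is ample. Letting $s$ tend to
zero, we see that $\Gamma$ is nef.

Finally, if $\Gamma$ is not big and $\Gamma^n\geq 0$, then
$0=\vol(\Gamma)\geq\Gamma^n\geq 0$, so equality holds.
\end{proof}

\section{Increasing sequences over projective varieties}\label{s.3}

\begin{theorem}\label{thm.seq}
Let $X$ be a projective variety, and let $\gamma_1\leq\gamma_2\leq\cdots$ be
classes in $N^1(X)$. Then $\gamma_i$ is nef for all large $i$ if and only if,
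for each subvariety $V\subset X$, the inequality
$\gamma_i^{\dim V}\cdot V\geq 0$ holds for infinitely many $i$.
\end{theorem}

\begin{proof}
The condition is necessary because a nef class has nonnegative top
self--intersection on every subvariety. We prove that it is sufficient by
induction on $n=\dim X$, the case $n=0$ being trivial.

The condition passes to subvarieties. A proper closed subset $Z\subset X$ has
finitely many irreducible components, each of dimension less than $n$. So the
induction hypothesis gives an integer $i(Z)$ such that $\gamma_i\vert_Z$ is
nef for all $i\geq i(Z)$.

First suppose that $\gamma_j$ is big for some $j$. Write $\gamma_j$ as the sum
of an ample class and the class of an effective $\mathbb R$--Cartier divisor,
and let $Z$ be the support of this divisor. If $C$ is a curve not contained in
$Z$, then
$$
\gamma_i\cdot C\,\geq\,\gamma_j\cdot C\,>\,0
$$
for all $i\geq j$. Hence $\gamma_i$ is nef for $i\geq\max\{j,\,i(Z)\}$.

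Now suppose that no $\gamma_j$ is big. Fix an effective very ample divisor
$Y\subset X$, and choose $j\geq i(Y)$ with $\gamma_j^n\geq 0$. By Proposition
\ref{pr.key} the class $\gamma_j$ is nef. So is $\gamma_i$ for every
$i\geq j$.
\end{proof}

Applying the theorem to the sequence $\eta+i\alpha$ we get:

\begin{corollary}\label{cor.twist}
Let $\alpha$ be a nef class and $\eta$ an arbitrary class on $X$. Then
$\eta+c\alpha$ is nef for some $c>0$ if and only if, for every subvariety $V$,
the polynomial $(\eta+t\alpha)^{\dim V}\cdot V$ in $t$ is either zero or has a
positive leading coefficient.
\end{corollary}

\begin{remark}
{\rm It is not enough to test the condition on curves. Let $\alpha$ be the
class in Mumford's example, and let $H$ be ample. On each curve the class
$i\alpha-H$ has positive degree for large $i$. But $i\alpha-H$ is never nef,
because $\alpha$ is not ample.}
\end{remark}

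\section{Faces of the nef cone}\label{s.4}

Fix a very ample divisor $H$ on $X$. We identify the closed cone of curves
$\overline{\rm NE}(X)$ with the cone of linear forms on $N^1(X)$ that are
nonnegative on $\Nef(X)$.

\begin{proposition}\label{pr.span}
Let $\alpha$ be a nef class. For $\eta\in N^1(X)$, the conditions below are
equivalent.
\begin{enumerate}
\item The class $\eta$ lies in the linear span of $F(\alpha)$.
\item There is $c>0$ with $-c\alpha\leq\eta\leq c\alpha$.
\item For every null subvariety $V$ of $\alpha$, we have
$\alpha^j\cdot\eta^{\dim V-j}\cdot V=0$ for all $0\leq j\leq\dim V$.
\end{enumerate}
\end{proposition}

\begin{proof}
The classes satisfying (2) form a vector space containing $F(\alpha)$, so (1)
implies (2). If (2) holds, then $c\alpha+\eta\in F(\alpha)$, which gives (1).

Assume (2), and let $V$ be a null subvariety of dimension $d$. The classes
$\beta_\pm=c\alpha\pm\eta$ are nef, and $(\beta_++\beta_-)^d\cdot V=0$. Every
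term in the binomial expansion is nonnegative, so every term vanishes. As
$\alpha$ and $\eta$ are linear combinations of $\beta_+$ and $\beta_-$, we get
(3).

Assume (3). For a subvariety $V$ of dimension $d$, the polynomial
$(\pm\eta+t\alpha)^d\cdot V$ is zero if $V$ is null. Otherwise its leading
coefficient is $\alpha^d\cdot V>0$. So (2) follows from Corollary
\ref{cor.twist}.
\end{proof}

\begin{theorem}\label{thm.face}
For nef classes $\alpha$ and $\beta$ on $X$, the conditions below are
equivalent.
\begin{enumerate}
\item The class $\alpha-\epsilon\beta$ is nef for some $\epsilon>0$.
\item For every subvariety $V$ there is $\epsilon_V>0$ such that
$(\alpha-\epsilon_V\beta)\vert_V$ is pseudoeffective.
\item Every null subvariety $V$ of $\alpha$ satisfies
$\alpha^{\dim V-1}\cdot\beta\cdot V=0$.
\item The classes $\alpha$ and $\alpha+\beta$ have the same null subvarieties.
\end{enumerate}
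\end{theorem}

\begin{proof}
Nef classes are pseudoeffective, so (1) implies (2). If (2) holds and $V$ is a
null subvariety of $\alpha$ of dimension $d$, then
$$
0\,\leq\,\alpha^{d-1}\cdot(\alpha-\epsilon_V\beta)\cdot V
\,=\,-\epsilon_V\,(\alpha^{d-1}\cdot\beta\cdot V)\,\leq\,0\, .
$$
Hence (2) implies (3).

Assume (3). Every null subvariety of $\alpha+\beta$ is null for $\alpha$.
Conversely, let $V$ be null for $\alpha$, of dimension $d$. Let $\nu$ be the
largest integer such that $\alpha^\nu\cdot H^{d-\nu}\cdot V>0$, so
$0\leq\nu<d$. We claim that
\begin{equation}\label{eq.van}
\alpha^j\cdot\beta\cdot H^{d-1-j}\cdot V\,=\,0\qquad\text{for }\ \nu\leq j\leq d-1\, .
\end{equation}
For $j>\nu$ this holds because $\beta\leq bH$ for some $b$. For $j=\nu$,
represent $H^{d-\nu-1}\cdot V$ by an effective cycle of dimension $\nu+1$. By
the choice of $\nu$, each component of this cycle is null for $\alpha$.
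Applying (3) to these components proves the claim.

Put $\alpha_\delta=\alpha+\delta H$ for $0<\delta\leq 1$. Expanding in powers
of $\delta$ and using Eq. \eqref{eq.van}, we find positive constants $c_1$ and
$c_2$, independent of $\delta$, such that
$$
\alpha_\delta^d\cdot V\,\geq\,c_1\delta^{d-\nu}\qquad\text{and}\qquad
\alpha_\delta^{d-1}\cdot\beta\cdot V\,\leq\,c_2\delta^{d-\nu}\, .
$$
Thus $\alpha_\delta^{d-1}\cdot(\alpha_\delta+\beta)\cdot V\leq
c_3(\alpha_\delta^d\cdot V)$, where $c_3=1+c_2/c_1$. Now Eq. \eqref{KT},
applied on $V$ to $\alpha_\delta$ and $\alpha_\delta+\beta$, gives
$$
(\alpha_\delta+\beta)^d\cdot V\,\leq\,c_3^d\,(\alpha_\delta^d\cdot V)\, .
$$
The right--hand side tends to zero with $\delta$. So $V$ is null for
$\alpha+\beta$, and (4) holds.

Finally, assume (4), and let $V$ be a null subvariety of $\alpha$ of dimension
$d$. All terms in the expansion of $(\alpha+\beta)^d\cdot V$ are nonnegative,
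so they all vanish. By Proposition \ref{pr.span} we have $\beta\leq c\alpha$
for some $c>0$, which is (1).
\end{proof}

\begin{corollary}\label{cor.exp}
For every nef class $\alpha$ there are finitely many null subvarieties
$V_1,\cdots,V_m$ of $\alpha$ such that
$$
F(\alpha)\,=\,\Nef(X)\cap z^\perp\, ,\qquad\text{where }\
z\,=\,\sum_{i=1}^m\alpha^{\dim V_i-1}\cdot V_i\,\in\,\overline{\rm NE}(X)\, .
$$
In particular, every face of $\Nef(X)$ is exposed.
\end{corollary}

\begin{proof}
Each null subvariety $V$ defines a linear form $\alpha^{\dim V-1}\cdot V$ on
$N^1(X)$ which is nonnegative on $\Nef(X)$. Choose $V_1,\cdots,V_m$ whose
forms span the same vector space as all of these forms. A nef class is
annihilated by $z$ if and only if it is annihilated by each summand of $z$,
and this is condition (3) of Theorem \ref{thm.face}. For the last assertion,
note that a face equals $F(\alpha)$ for any $\alpha$ in its relative interior.
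\end{proof}

A surjective morphism of varieties induces a surjection of closed cones of
curves. The next proposition is the corresponding statement for a face that
need not come from a morphism.

\begin{proposition}\label{pr.lift}
Let $\alpha$ be a nef class, and let $\Lambda$ be the linear span of
$F(\alpha)$. There is a constant $c>0$ such that $\eta+ct\alpha$ is nef
whenever $\eta\in\Lambda$, $t\geq 0$ and $\eta+tH$ is nef. Every linear form
on $\Lambda$ that is nonnegative on $F(\alpha)$ is the restriction of an
element of $\overline{\rm NE}(X)$.
\end{proposition}

\begin{proof}
For the first assertion we may assume that $t=1$. By induction on $\dim V$, we
will find for each subvariety $V$ a constant $c_V$ such that
$(\eta+c_V\alpha)\vert_V$ is nef for all $\eta\in\Lambda$ with $\eta+H$ nef.

If $\alpha\vert_V$ is big, then $(b\alpha-H)\vert_V$ is big for some $b>0$. So
it is positive on all curves not contained in a certain proper closed subset
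$Z\subset V$. On these curves $\eta+b\alpha$ is positive too. Take $c_V$ to be
larger than $b$ and larger than the constants for the components of $Z$.

If $\alpha\vert_V$ is not big, take $c_V$ to be larger than the constants for
the components of a hyperplane section of $V$. By Proposition \ref{pr.span},
the class $(\eta+c_V\alpha)\vert_V$ has top self--intersection zero. It is not
big, since it is bounded above by a multiple of $\alpha\vert_V$. Hence it is
nef by Proposition \ref{pr.key}. We set $c=c_X$.

Now let $\ell$ be a linear form on $\Lambda$ which is nonnegative on
$F(\alpha)=\Nef(X)\cap\Lambda$. The function
$$
q(x)\,=\,c\,\ell(\alpha)\cdot\min\{t\geq 0\,\mid\,x\leq tH\}
$$
on $N^1(X)$ is sublinear. If $x\in\Lambda$ and $x\leq tH$ with $t\geq 0$, then
$x\leq ct\alpha$ by the first assertion. Therefore $\ell\leq q$ on $\Lambda$.
By the Hahn--Banach theorem, $\ell$ extends to a linear form $z\leq q$ on
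$N^1(X)$. For any nef $\beta$ we have $z(-\beta)\leq q(-\beta)=0$, so
$z\in\overline{\rm NE}(X)$.
\end{proof}

\section{Thresholds, fibrations and families}\label{s.5}

\begin{corollary}\label{cor.alg}
Let $L$ and $L'$ be Cartier divisors on $X$, and let $t_0$ be a boundary point
of the set $\{t\in{\mathbb R}\,\mid\,L+tL'\text{ is nef}\,\}$. Then there is a
subvariety $V$ such that the polynomial $(L+tL')^{\dim V}\cdot V$ is nonzero
and vanishes at $t_0$. In particular, $t_0$ is an algebraic number of degree
at most $\dim X$.
\end{corollary}

\begin{proof}
The class $\alpha=L+t_0L'$ is nef. Suppose that the polynomial is identically
zero for every null subvariety of $\alpha$. Then Proposition \ref{pr.span}
shows that $\alpha\pm\epsilon L'$ is nef for all small $\epsilon>0$. This
contradicts the choice of $t_0$.
\end{proof}

\begin{corollary}
Let $\alpha$ be a nef class, and let $R\subset N^1(X)$ be the smallest
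subspace defined over $\mathbb Q$ that contains $\alpha$. Then $\alpha$ is a
positive linear combination of rational nef classes if and only if
$\eta^{\dim V}\cdot V=0$ for all $\eta\in R$ and all null subvarieties $V$ of
$\alpha$.
\end{corollary}

\begin{proof}
By Proposition \ref{pr.span}, the condition says that $R$ is contained in the
span of $F(\alpha)$. If it holds, then a neighborhood of $\alpha$ in $R$
consists of nef classes, and $\alpha$ lies inside a simplex with rational
vertices in this neighborhood. Conversely, let $\alpha=\sum a_i\beta_i$ with
$a_i>0$ and $\beta_i$ rational and nef. Each $\beta_i$ lies in $F(\alpha)$,
and $R$ is contained in the span of the $\beta_i$.
\end{proof}

Let $f:X\longrightarrow B$ be a surjective morphism to a smooth projective
curve, and let $F$ be the class of a fiber.

\begin{theorem}\label{thm.fib}
Let $L$ be a Cartier divisor on $X$ which is nef on every fiber of $f$. Then
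$L-tF$ is nef for some $t\in\mathbb R$ if and only if $L^d\cdot V\geq 0$ for
every subvariety $V$, of dimension $d\geq 1$, with $L^{d-1}\cdot F\cdot V=0$.
In that case
$$
\max\{t\,\mid\,L-tF\text{ is nef}\,\}\,=\,
\min_V\ \frac{L^{\dim V}\cdot V}{(\dim V)\,(L^{\dim V-1}\cdot F\cdot V)}\,\in\,{\mathbb Q}\, ,
$$
where $V$ runs over the subvarieties for which the denominator is positive.
\end{theorem}

\begin{proof}
Since distinct fibers are disjoint, we have
\begin{equation}\label{eq.lin}
(L-tF)^d\cdot V\,=\,L^d\cdot V-td\,(L^{d-1}\cdot F\cdot V)\, .
\end{equation}
Here $L^{d-1}\cdot F\cdot V\geq 0$, because $L$ is nef on the fibers. So the
first assertion is Corollary \ref{cor.twist} with $\alpha=F$.

Assume that $L-tF$ is nef for some $t$. The set of such $t$ is closed, and any
curve dominating $B$ shows that it is bounded above. Let $\mu$ be its maximum.
By Eq. \eqref{eq.lin}, each of the quotients in the theorem is at least $\mu$.
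By Corollary \ref{cor.alg}, there is a subvariety for which the polynomial in
Eq. \eqref{eq.lin} is nonzero and vanishes at $\mu$. For this subvariety the
denominator is positive and the quotient equals $\mu$.
\end{proof}

Nefness fails to be an open condition for real classes over $\mathbb C$
\cite{Les}, and for line bundles in mixed characteristic \cite{Lan}. We do not
decide whether it is open for line bundles over $\mathbb C$. However, over any
base the answer depends only on the face in which the line bundle lies.

\begin{proposition}
Let ${\mathcal X}\longrightarrow S$ be a projective morphism to an integral
noetherian scheme. Let $L$ and $L'$ be line bundles on $\mathcal X$ which are
nef on the geometric generic fiber and satisfy $L\leq cL'$ and $L'\leq cL$
there, for some $c>0$. Then there is a dense open subset of $S$ such that, at
each of its geometric points $s$, the line bundle $L_s$ is nef if and only if
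$L'_s$ is nef.
\end{proposition}

\begin{proof}
We are free to shrink $S$, to replace it by a finite cover, and to treat the
irreducible components of $\mathcal X$ one at a time. So we may assume that
the morphism is flat, with geometrically integral fibers of dimension $n$. We
use induction on $n$, the case $n=0$ being trivial. By symmetry it is enough
to show that $L'_s$ is nef if $L_s$ is nef.

Suppose that $L'$ is big on the generic fiber. After shrinking $S$, a multiple
of $L'$ is the sum of a relatively ample divisor and an effective divisor $Z$
that contains no fiber. Then $L'_s$ is positive on the curves not contained in
$Z_s$, and we apply the induction hypothesis to $Z$.

Otherwise $(L')^n=L^n=0$ on every fiber. After shrinking $S$, choose a
relatively very ample effective divisor $H$ that contains no fiber. Let
$\nu<n$ be the largest integer with $L^\nu\cdot H^{n-\nu}>0$. As $L'\leq cL$
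on the generic fiber, we have $L^\nu\cdot L'\cdot H^{n-\nu-1}=0$ there, and
hence on every fiber. If $L_s$ is nef, this equation shows that $L'_s$ is not
big. By the induction hypothesis we may assume that $L'_s$ is nef on $H_s$. So
$L'_s$ is nef by Proposition \ref{pr.key}.
\end{proof}

\section{Criterion for principal bundles}\label{s.6}

In this section the ground field is $\mathbb C$. Take a simple algebraic group
$G$, a parabolic subgroup $P\subsetneq G$, and a character $\chi$ of $P$ that
defines an ample line bundle on $G/P$. (Any nontrivial antidominant character
becomes such a character after enlarging $P$.) Put $r=\dim G/P$, and let $W_m$
be the irreducible $G$--module of sections of the $m$--th power of this line
bundle.

Let $E_G$ be a principal $G$--bundle over a variety $M$. We write
$\phi:E_G/P\longrightarrow M$ for the projection, $L_\chi$ for the divisor on
$E_G/P$ given by $\chi$, and $E_G(W)$ for the vector bundle associated to a
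$G$--module $W$. The determinant of $E_G(W)$ is trivial, and
$\phi_*{\mathcal O}(mL_\chi)=E_G(W_m)$.

The following lemma is a quantitative form of \cite[Proposition 2.2]{BB}, and
the construction of sections in its proof is taken from there.

\begin{lemma}\label{lem.curve}
There is a constant $b>0$, depending only on $(G,P,\chi)$, with the following
property. Let $M$ be a smooth curve, and let $F$ be a fiber of $\phi$. If
$L_\chi+tF$ is nef, then $\mu_{\max}(\ad(E_G))\leq bt$. Conversely,
$L_\chi+tF$ is nef if $t\geq b\,\mu_{\max}(\ad(E_G))$.
\end{lemma}

\begin{proof}
Put $s(W)=\mu_{\max}(E_G(W))\geq 0$. In characteristic zero we have
$s(W\otimes W')=s(W)+s(W')$. Let $W$ and $W'$ be nontrivial irreducible
modules, and let $k$ be the order of the center of $G$. The kernel of $W$ is
central, so every irreducible summand of $(W')^{\otimes k}$ occurs in some
tensor power of $W$. Hence $s(W')$ is at most a constant times $s(W)$, with a
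constant that depends only on $W$ and $W'$. It therefore suffices to prove the
two assertions with $W_1$ and $W_1^*$, respectively, in place of the adjoint
module.

Assume that $L_\chi+tF$ is nef. Let $Q\subset E_G(W_1)$ be the maximal
destabilizing subbundle. The image of the semistable bundle $Q^{\otimes m}$ in
$E_G(W_m)$ is nonzero, so its slope is at least $m\,s(W_1)$. By the
Riemann--Roch theorem, $mL_\chi-j_mF$ is linearly equivalent to an effective
divisor for some integers $j_m=m\,s(W_1)+O(1)$. All the bundles $E_G(W_m)$
have degree zero, so $L_\chi^{r+1}=0$. Consequently,
$$
0\,\leq\,(L_\chi+tF)^r\cdot(mL_\chi-j_mF)\,=\,(mrt-j_m)(L_\chi^r\cdot F)\, .
$$
Letting $m$ tend to infinity we get $s(W_1)\leq rt$.

For the converse, note that $L_\chi$ is the pullback of the tautological class
$\xi$ on ${\mathbb P}(E_G(W_1))$. By \cite[Section 3]{Mi}, the class $\xi+tF$
is nef if $t\geq-\mu_{\min}(E_G(W_1))=s(W_1^*)$.
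\end{proof}

Now let $M$ be any variety, with a nef Cartier divisor $D$ and a very ample
divisor $H$. We use the same letters for their pullbacks. Let $V\subset M$ be
a null subvariety of $D$ of dimension $d$, and let $\nu<d$ be the largest
integer with $D^\nu\cdot H^{d-\nu}\cdot V>0$. Fix a desingularization
$\widetilde V\longrightarrow V$, and consider the movable curve class
$$
\theta_V\,=\,D^\nu\cdot H^{d-\nu-1}
$$
on $\widetilde V$. It satisfies $D\cdot\theta_V=0$ and $H\cdot\theta_V>0$. We
say that $E_G$ is \textit{$D$--semistable on $V$} if the pullback of
$\ad(E_G)$ to $\widetilde V$ is slope semistable with respect to $\theta_V$.
Tensor products of bundles that are semistable with respect to a movable class
are again semistable \cite[Theorem 4.2]{GKP}.

Define characteristic classes of $E_G$ by
$$
\sigma_k(E_G)\,=\,\phi_*(c_1(L_\chi)^{r+k})\,\in\,H^{2k}(M,\,{\mathbb Q})\, .
$$
Since $G$ is simple, $\sigma_1(E_G)=0$, and $\sigma_2(E_G)$ is a multiple of
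$c_2(\ad(E_G))$. For a null subvariety $V$ of dimension $d$ we have
\begin{equation}\label{eq.gys}
(L_\chi+tD)^{r+d}\cdot\phi^{-1}(V)\,=\,
\sum_{k=2}^d\binom{r+d}{r+k}\,t^{d-k}\,(\sigma_k(E_G)\cdot D^{d-k}\cdot V)\, .
\end{equation}

\begin{lemma}\label{lem.null}
Let $V$ be a null subvariety of $D$.
\begin{enumerate}
\item If $E_G$ is $D$--semistable on $V$, then $L_\chi+tD$ is not big on
$\phi^{-1}(V)$ for any integer $t$.
\item If $L_\chi+cD$ is nef on $\phi^{-1}(V)$ for some $c>0$, then $E_G$ is
$D$--semistable on $V$, and the polynomial in Eq. \eqref{eq.gys} is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $L_\chi+tD$ is big on $\phi^{-1}(V)$. Then $m(L_\chi+tD)-H$ has a
nonzero section there for some $m$ divisible by the order of the center of
$G$. This section embeds ${\mathcal O}(H-mtD)$, which has positive degree with
respect to $\theta_V$, in the pullback of $E_G(W_m)$ to $\widetilde V$. So
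this pullback is not semistable. But $W_m$ is a direct summand of a tensor
power of the adjoint module. Hence $E_G$ is not $D$--semistable on $V$, which
proves (1).

Under the hypothesis of (2), apply Lemma \ref{lem.curve} to the pullback of
$E_G$ to each smooth curve mapping to $V$. As $\ad(E_G)$ is self--dual, we
find that $\ad(E_G)\otimes{\mathcal O}(c'D)$ is nef on $V$ for any integer
$c'\geq bc$. Let $Q$ be a torsion--free quotient of the pullback of $\ad(E_G)$
to $\widetilde V$. Then $c_1(Q)+c'\,{\rm rank}(Q)D$ is pseudoeffective, being
the direct image of a nef class on a modification of $\widetilde V$. Since
$D\cdot\theta_V=0$, we get $c_1(Q)\cdot\theta_V\geq 0$. So $E_G$ is
$D$--semistable on $V$. By (1), for every integer $t\geq c$ the divisor
$L_\chi+tD$ is nef and not big on $\phi^{-1}(V)$. The polynomial therefore has
infinitely many roots.
\end{proof}

\begin{theorem}\label{thm.G}
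Let $E_G$ be a principal $G$--bundle over a complex projective variety $M$,
and let $D$ be a nef Cartier divisor on $M$. The conditions below are
equivalent.
\begin{enumerate}
\item The divisor $L_\chi+cD$ on $E_G/P$ is nef for some $c>0$.
\item There is $c>0$ such that
$$
\mu_{\max}(\psi^*\ad(E_G))\,\leq\,c\cdot\deg(\psi^*D)
$$
for every morphism $\psi$ from a smooth projective curve to $M$.
\item For every subvariety $V\subset M$ of dimension $d\geq 1$ with
$D^d\cdot V=0$ and $D^{d-1}\cdot H\cdot V>0$, the bundle $E_G$ is
$D$--semistable on $V$, and $\sigma_k(E_G)\cdot D^{d-k}\cdot V=0$ for
$2\leq k\leq d$.
\end{enumerate}
\end{theorem}

\begin{proof}
A divisor on $E_G/P$ is nef if and only if its pullback to $(\psi^*E_G)/P$ is
nef for every $\psi$ as in (2). So (1) and (2) are equivalent by Lemma
\ref{lem.curve}. By Lemma \ref{lem.null}(2), condition (1) implies (3).

Assume (3). We will show, by induction on $d=\dim V$, that for every
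subvariety $V\subset M$ the divisor $L_\chi+cD$ is nef on $\phi^{-1}(V)$ for
all large $c$. This is clear for $d=0$, so let $d\geq 1$. Fix an integer $u>0$
such that $L_\chi+uH$ is ample.

Suppose first that $D^d\cdot V>0$. Then $(c_0D-uH)\vert_V$ is big for some
$c_0$, so it is positive on all curves not contained in a certain proper
closed subset $Z\subset V$. For $c\geq c_0$, the divisor $L_\chi+cD$ is then
positive on every curve in $\phi^{-1}(V)$ that is not contained in
$\phi^{-1}(Z)$. The induction hypothesis takes care of $\phi^{-1}(Z)$.

Now suppose that $V$ is null for $D$. Take a hyperplane section $Y\subset V$.
By induction there is an integer $c>0$ such that $\Gamma=L_\chi+cD$ is nef on
$\phi^{-1}(Y)$. We will show that $\Gamma$ is nef on $\phi^{-1}(V)$.

If $D^{d-1}\cdot H\cdot V>0$, then by (3), Lemma \ref{lem.null}(1) and Eq.
\eqref{eq.gys}, the restriction of $\Gamma$ to $\phi^{-1}(V)$ is not big and
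has top self--intersection zero. The divisor $\phi^{-1}(Y)$ is nef, and a
multiple of $\Gamma+u\,\phi^{-1}(Y)$ is very ample. So Proposition
\ref{pr.key} applies.

If $D^{d-1}\cdot H\cdot V=0$, then $d\geq 2$, and every subvariety
$V'\subset V$ of dimension $d-1$ is null for $D$. Each curve in $\phi^{-1}(V)$
lies over some such $V'$, so it is enough to show that $\Gamma$ is nef on
$\phi^{-1}(V')$. This is already known if $V'\subset Y$. Otherwise, the
induction hypothesis and Lemma \ref{lem.null} show that the restriction of
$\Gamma$ to $\phi^{-1}(V')$ is not big and has top self--intersection zero.
Proposition \ref{pr.key}, applied with the divisor $\phi^{-1}(Y\cap V')$,
shows that this restriction is nef.

The case $V=M$ of what we have proved is condition (1).
\end{proof}

\begin{remark}
{\rm Condition (2) does not involve $P$ or $\chi$, so conditions (1) and (3)
do not depend on them either. When $M$ is a surface, only the second Chern
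class of $\ad(E_G)$ enters into (3). In higher dimensions we do not know
whether the conditions on $\sigma_k(E_G)$ with $k\geq 3$ can be omitted.}
\end{remark}

\end{document}
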